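\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\We}{W_{\mathrm{ext}}}
\newcommand{\Wa}{W_{\mathrm{aff}}}
\newcommand{\Sa}{S_{\mathrm{aff}}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Iu}{I_{\mathrm{u}}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\Tilt}{\mathsf{Tilt}}
\newcommand{\Perv}{\mathsf{Perv}}
\newcommand{\modf}{\mathrm{mod}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
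\newcommand{\ch}{\mathrm{ch}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\hT}{\widehat{\mathscr{T}}}
\newcommand{\hD}{\widehat{\mathscr{D}}}
\newcommand{\simto}{\xrightarrow{\sim}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[A geometric model for all blocks of Frobenius kernels]{A geometric model for all blocks of Frobenius kernels in very good characteristic}
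\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Achar and Riche defined categories of modules over the regular perverse sheaf on an affine Grassmannian, and showed that they have the formal properties of blocks of $\bG_1\bT$-modules. We prove that every extended block of $\bG_1\bT$-modules, regular or singular, is equivalent to one of these categories. This holds for general linear groups in every characteristic, and for simply connected semisimple groups in very good characteristic. It follows from a Finkelberg--Mirkovi\'c equivalence for all blocks of $\bG$, which we establish in the same generality.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Let $\bk$ be an algebraic closure of $\mathbb{F}_\ell$. Let $\bG$ be a connected reductive $\bk$-group, with maximal torus $\bT$, Frobenius kernel $\bG_1$ and Coxeter number $h$. Let $G$ be the reductive group, over an algebraically closed field $\kappa$ of characteristic $p\neq 0,\ell$, whose Langlands dual is $H:=\bG^{(1)}$, and let $\Gr$ be its affine Grassmannian.

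Each finitary set $A$ of affine simple reflections determines a category $\Perv_A$ of Whittaker perverse $\bk$-sheaves on $\Gr$. Achar and Riche~\cite{AR} study the category $\modf^\bY_A(\cR)$ of finitely generated graded modules over the regular perverse sheaf $\cR$ in the ind-completion of $\Perv_A$. Their main theorem (\cite[Theorem~1.1]{AR} and its Whittaker version) says that this category \emph{resembles} a block of $\bG_1\bT$-modules: it has finite length, it contains analogues of baby Verma and co-Verma modules, and its projective objects are injective and filtered by these.

For $A=\varnothing$, the Finkelberg--Mirkovi\'c conjecture~\cite{FM} implies that this category \emph{is} the extended principal block, see~\cite[Proposition~1.3]{AR}. Bezrukavnikov and Riche~\cite{BR3} have since proved that conjecture for $\ell>h$ (for $\ell>h+1$ in types $\mathbf{E}_7$ and $\mathbf{E}_8$), and in a few boundary cases such as $\mathrm{GL}_\ell$. Their argument uses localization at a regular weight, and no such weight exists if $\ell<h$.

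In this paper we identify every extended block with one of the categories of~\cite{AR}, under assumptions that do not involve $h$.

\subsection{Main results}
\label{ss:main}

We assume throughout that
\begin{equation}
\label{eqn:hyp}
\begin{array}{c}
\text{$\bG$ is a product of general linear groups and of simply connected}\\
\text{quasi-simple groups for which $\ell$ is very good.}
\end{array}
\end{equation}
Thus $\ell$ is arbitrary for $\mathrm{GL}_n$, prime to $n$ for $\mathrm{SL}_n$, odd in types $\mathbf{B}$, $\mathbf{C}$, $\mathbf{D}$, at least $5$ in types $\mathbf{G}_2$, $\mathbf{F}_4$, $\mathbf{E}_6$, $\mathbf{E}_7$, and at least $7$ in type $\mathbf{E}_8$.

Let $\bY=X^*(\bT)$. The extended affine Weyl group $\We=W\ltimes\bY$ acts on $\bY$ by $(t_\nu v)*\lambda=v(\lambda)+\ell\nu$. Fix $\varsigma\in\bY$ which pairs to $1$ with the simple roots of $G$, and let $\fA$ be the fundamental alcove. For $\lambda\in\bY\cap\ell\overline{\fA}$ and $w\in\We$ we set
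\[
A(\lambda)=\{s\in\Sa\mid s*\lambda=\lambda\},\qquad \wt_\lambda(w)=w^{-1}*\lambda-\varsigma .
\]
Let $\Rep_\lambda(\bG)$ and $\Rep_\lambda(\bG_1\bT)$ be the categories of finite-dimensional modules whose composition factors have highest weights in $\wt_\lambda(\We)$. By the linkage principle, $\Rep(\bG)$ and $\Rep(\bG_1\bT)$ are direct sums of such \emph{extended blocks}.

The category $\Rep(H)$ acts on $\Rep_\lambda(\bG)$ by tensor product with Frobenius pullbacks. It acts on $\Perv_A$ by right convolution, through the Satake equivalence $\cS$ normalized as in~\S\ref{ss:whit}.

\begin{thm}
\label{thm:main}
Let $\lambda\in\bY\cap\ell\overline{\fA}$ and $A=A(\lambda)$.
\begin{enumerate}
\item
\label{it:main-G}
There is an equivalence of right $\Rep(H)$-module categories
\[
\Perv_A\simto\Rep_\lambda(\bG).
\]
It sends the simple, standard, costandard and indecomposable tilting objects labeled by $w$ to the simple, Weyl, induced and indecomposable tilting modules of highest weight $\wt_\lambda(w)$.
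\item
\label{it:main-G1T}
There is an equivalence of categories
\[
\modf^\bY_A(\cR)\simto\Rep_\lambda(\bG_1\bT)
\]
under which the free module functor $\Phi^A$ corresponds to restriction from $\bG$ to $\bG_1\bT$. It sends the simple object, the baby Verma module, the baby co-Verma module and the injective hull labeled by $w$ in~\cite{AR} to $\widehat{L}(\nu)$, $\widehat{Z}(\nu)$, $\widehat{Z}'(\nu)$ and $\widehat{Q}(\nu)$, where $\nu=\wt_\lambda(w)$.
\end{enumerate}
\end{thm}

If $\ell\geq h$ one can take $\lambda=\varsigma$, and then $A=\varnothing$. This gives the Finkelberg--Mirkovi\'c conjecture under~\eqref{eqn:hyp}, including the cases $(\mathbf{E}_7,19)$ and $(\mathbf{E}_8,31)$ which are excluded in~\cite{BR3}.

\subsection{Some comments on Theorem~\ref{thm:main}}

Besides~\cite{BR3}, the closest earlier results are the following. The case of the Steinberg block in~\eqref{it:main-G} is the Iwahori--Whittaker model of~\cite{BGMRR}, where singular versions of the conjecture are also suggested. A graded singular version is proved for $\ell>h$ in~\cite{ACR}. In arbitrary characteristic, Riche and Williamson~\cite{RW} describe the tilting modules in all blocks by parity sheaves on partial affine flag varieties. That is the Koszul dual geometry; to pass to $\bG_1\bT$ one needs perverse sheaves on $\Gr$, and compatibility with the Frobenius twist.

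Our strategy is to make the monoidal category $\Tilt(\bG)$ of tilting modules act on the direct sum of the categories $\Perv_{A(\lambda)}$. Once such an action exists, a character computation and a property of Steinberg modules force this sum to be $\Rep(\bG)$. A Tannakian argument then forces convolution to be the Frobenius twist. The main theorems of~\cite{BR2,BR3,RW} are not used.

Several ingredients are adapted from elsewhere.
\begin{itemize}
\item Our bimodules are a singular variant (cf.~\cite{Wi}) of those of Abe~\cite{Ab}. Viewing the Satake equivalence as a functor to singular Soergel bimodules follows Elias~\cite{El}.
\item The completion procedure of~\S\ref{ss:completion} is a form of Hazi's matrix recursion~\cite{Ha}. It is an algebraic counterpart of the Smith--Treumann localization used in~\cite{RW,Ci}.
\item Theorem~\ref{thm:soergel} is essentially a main result of~\cite{BR2}, where stronger bounds on $\ell$ are imposed for $G$ of type $\mathbf{B}$, $\mathbf{E}_7$ or $\mathbf{E}_8$. We prove it using a Whittaker module, as in~\cite{BY,HNY,DLYZ}; the treatment of length-zero elements follows~\cite{DLYZ}.
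\item The splitting property of Steinberg modules used in Lemma~\ref{lem:faithful} is familiar from the theory of abelian envelopes~\cite{BEO}. Proposition~\ref{prop:rigidity} is a modular analogue of a result of Neshveyev and Tuset~\cite{NT}.
\end{itemize}

\begin{rmk}
The structural results of~\cite{AR} also hold for bad primes, and for subsets $A$ not of the form $A(\lambda)$, such as $A=\varnothing$ when $\ell<h$. Theorem~\ref{thm:main} does not cover these cases. Our equivalences depend on choices, and we do not compare them with that of~\cite{BR3}.
\end{rmk}

\subsection{The geometric version of Donkin's conjecture}

In~\cite[\S8.3]{AR} it is asked whether certain indecomposable tilting sheaves $\mathsf{T}^A_{w_Aw^\triangle}$, with $w$ restricted, give indecomposable $\cR$-modules. Having access to primes below $h$ allows us to show that this can fail. Let $2\rho$ be the sum of the positive roots of $\bG$, and let $w_\circ\in W$ be the longest element.

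\begin{cor}
\label{cor:donkin}
Let $A=A(\lambda)$ and $w\in{}^A\We^\res$. Then $\Phi^A(\mathsf{T}^A_{w_Aw^\triangle})$ is indecomposable if and only if the tilting module $T(2(\ell-1)\rho+w_\circ\wt_\lambda(w))$ is indecomposable over $\bG_1\bT$.

If $G=\mathrm{SO}_{2n+1}$ with $n\geq3$ and $\ell=3$, there exists $w\in\We^\res$ such that $\Phi^\varnothing(\mathsf{T}_{w^\triangle})$ is decomposable.
\end{cor}

\subsection{Contents of the paper}

Section~\ref{sec:comb} collects some combinatorics. In Section~\ref{sec:bim} we send tilting modules to matrices of singular Soergel bimodules, and in Section~\ref{sec:perv} we make these bimodules act on perverse sheaves. Section~\ref{sec:rep} contains three statements about $\Rep(\bG)$ that involve no geometry. Theorem~\ref{thm:main} and Corollary~\ref{cor:donkin} are proved in Section~\ref{sec:proof}. All categories and functors are $\bk$-linear.

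\section{Combinatorics of the affine Weyl group}
\label{sec:comb}

\subsection{Notation}

We follow~\cite[\S2]{AR}. We fix a maximal torus $T$ and a negative Borel subgroup $B$ of $G$, with lattices $\bX=X^*(T)$ and $\bY=X_*(T)$, roots $\fR$ and coroots $\fR^\vee$. We have $\We=\Omega\ltimes\Wa$, and $S\subset\Sa$ are the sets of simple reflections. We write $w(\cdot)$ for the undilated affine action of $\We$, and $\iota$ for the endomorphism $t_\nu v\mapsto t_{\ell\nu}v$, so that $w*\lambda=\iota(w)(\lambda)$.

Assumption~\eqref{eqn:hyp} has the following consequences. The group $\bX/\Z\fR$ is torsion-free, and $Z:=\bY/\Z\fR^\vee$ has no $\ell$-torsion. No root lies in $\ell\bX$ and no coroot lies in $\ell\bY$. The group $W$ acts faithfully on $\bY\otimes\bk$, and $\ell$ is not a torsion prime for $G$.

The set $\We^S$ of elements $w$ minimal in $wW$ consists of those for which $w^{-1}(\fA)$ is dominant. A subset $A\subset\Sa$ is \emph{finitary} if it generates a finite group $W_A$, whose longest element is then denoted $w_A$. The set ${}^A\We^S$ consists of the $w$ which are minimal in $W_Aw$ and satisfy $W_Aw\subset\We^S$. An element $w$ is \emph{restricted} if all simple roots take values in $(0,1)$ on $w^{-1}(\fA)$, and ${}^A\We^\res$ is the set of restricted elements of ${}^A\We^S$. By~\cite[\S2.4]{AR},
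\begin{equation}
\label{eqn:res}
{}^A\We^S=\{yt_{-\nu}: y\in{}^A\We^\res,\ \nu\in\bY_+\},
\end{equation}
and ${}^A\We:=\{yt_\nu: y\in{}^A\We^\res,\ \nu\in\bY\}$ is a set of representatives for $W_A\backslash\We$. The periodic order is defined by $y\preceq w$ if $yt_\nu\leq wt_\nu$ for $\nu$ sufficiently antidominant.

We fix a set $\Lambda\subset\bY\cap\ell\overline{\fA}$ of representatives for the finitely many $*$-orbits in $\bY$, containing the element considered in Theorem~\ref{thm:main}.

\subsection{Weights attached to alcoves}

\begin{lem}
\label{lem:weights}
Let $\lambda\in\Lambda$ and $A=A(\lambda)$.
\begin{enumerate}
\item The $*$-stabilizer of $\lambda$ in $\We$ is $W_A$, and it is finite.
\item The map $\wt_\lambda$ is a bijection from ${}^A\We^S$ to $\wt_\lambda(\We)\cap\bY_+$. It sends restricted elements to restricted weights, and conversely.
\item If $y\leq w$ in $\We^S$, or if $y\preceq w$ in $\We$, then $\wt_\lambda(y)\leq\wt_\lambda(w)$ in the dominance order.
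\end{enumerate}
\end{lem}

\begin{proof}
(1) If $t_\nu v$ fixes $\lambda$ then $\ell\nu\in\Z\fR^\vee$, hence $\nu\in\Z\fR^\vee$. So the stabilizer lies in $\Wa$, where the claim is standard.

(2) Set $\eta=w^{-1}*\lambda$. The alcoves whose closure contains $\eta/\ell$ are the $(aw)^{-1}(\fA)$ with $a\in W_A$. They are all dominant if and only if $\eta$ is strictly dominant, which gives the bijection. If $w\in{}^A\We^\res$ then $0<\langle\alpha,\eta\rangle\leq\ell$ for each simple root $\alpha$, so $\wt_\lambda(w)$ is restricted. Conversely, write $w=yt_{-\nu}$ as in~\eqref{eqn:res}. If $\wt_\lambda(w)=\wt_\lambda(y)+\ell\nu$ is restricted then $\nu$ is orthogonal to the roots, so $w$ is restricted.

(3) Since $\wt_\lambda(wt_\nu)=\wt_\lambda(w)-\ell\nu$, it suffices to treat the Bruhat order. By the chain property~\cite[Theorem~2.5.5]{BB} we can assume that $w^{-1}=ry^{-1}$, where $r$ is the reflection in a hyperplane $\{\beta=n\}$, with $\beta$ a positive root. This hyperplane separates $w^{-1}(\fA)$ from $\fA$ and $y^{-1}(\fA)$. These alcoves are dominant, so $n>0$ and $\langle\beta,y^{-1}*\lambda\rangle\leq\ell n$. Hence $\wt_\lambda(w)-\wt_\lambda(y)\in\Z_{\geq0}\beta^\vee$.
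\end{proof}

\section{Tilting modules and singular Soergel bimodules}
\label{sec:bim}

\subsection{Two rings}

Let $P=\mathrm{Sym}(\bX\otimes\bk)$ be the ring of functions on $\bY\otimes\bk$, with the action of $\We$ induced by the affine action. Let $R$ be the completion of $P$ at $0$, with maximal ideal $\fm$. We let $\We$ act on $R$ through its quotient $W$. The stabilizer of $0\in\bY\otimes\bk$ is $\iota(\We)$, and the action of $\iota(w)$ on $P$ induces that of $w$ on $R$.

The following lemma is the usual construction of a quasi-logarithm from a trace form.

\begin{lem}
\label{lem:log}
The ring $R$ is $W$-equivariantly isomorphic to the completion of $\bk[\bY]$ at the augmentation ideal.
\end{lem}

\begin{proof}
There is a finite $W$-stable set $\Sigma\subset\bY$ such that the form $\sum_{\nu\in\Sigma}\langle-,\nu\rangle\langle-,\nu\rangle$ on $\bX\otimes\bk$ is nondegenerate. Indeed, for a classical factor of $\bG$ take the weights of the natural representation; the discriminant is $1$ for $\mathrm{GL}_n$, $n$ for $\mathrm{SL}_n$, and a power of $2$ otherwise. For an exceptional factor take the roots; the discriminant is then a product of bad primes. The $W$-equivariant map $x\mapsto\sum_{\nu\in\Sigma}\langle x,\nu\rangle(e^\nu-1)$ identifies $\bX\otimes\bk$ with the cotangent space $\bY\otimes\bk$ of $\bk[\bY]$, so it induces an isomorphism of completions.
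\end{proof}

\subsection{Bimodules with a generic grading}
\label{ss:bim}

Let $O$ be $P$ or $R$, and let $K$ be its fraction field. For $A$ finitary, $W_A$ acts faithfully on $O$, and we write $O^A$ for the invariants. We only consider subsets $A$ such that $O$ has a basis over $O^A$ containing $1$. This holds for $O=P$ and $A=S$ by~\cite{De}.

An object of ${}_B\cC_A(O)$ is an $(O^B,O^A)$-bimodule $N$, finitely generated and projective on each side, together with a decomposition into $K$-subspaces
\[
N_K:=K\otimes_{O^B}N\otimes_{O^A}O=\bigoplus_{w\in\We}N^w
\]
satisfying two conditions:
\begin{itemize}
\item $nf=w(f)n$ for $n\in N^w$ and $f\in O$;
\item $b\otimes1\otimes a$ maps $N^w$ to $N^{bwa^{-1}}$ for $b\in W_B$ and $a\in W_A$.
\end{itemize}
Morphisms are the bimodule maps which preserve the gradings. We will often use the following observation.
\begin{equation}
\label{eqn:auto}
\begin{array}{c}
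\text{If the degrees occurring in $N\oplus N'$ act on $O$ in pairwise distinct ways,}\\
\text{then every bimodule map $N\to N'$ is a morphism.}
\end{array}
\end{equation}

For $N'\in{}_C\cC_B(O)$ and $N\in{}_B\cC_A(O)$ we set $N'N=N'\otimes_{O^B}N$. The diagonal action of $W_B$ on $N'_K\otimes_KN_K$ preserves the total degree, and its invariants are $(N'N)_K$. This defines the grading on $(N'N)_K$. We obtain a bicategory, whose constraints are those of ordinary bimodules.

Let $I_A\in{}_\varnothing\cC_A(O)$ and $J_A\in{}_A\cC_\varnothing(O)$ be the bimodule $O$. These objects and the identity $O^A$ are graded by the decomposition $K\otimes_{O^A}O=\bigoplus_{a\in W_A}K$. By~\eqref{eqn:auto}, $I_A$ is left adjoint to $J_A$, and the unit $O^A\to J_AI_A$ is a split monomorphism. The associated coalgebra is
\[
C_A=I_AJ_A=O\otimes_{O^A}O .
\]
For $N\in{}_B\cC_A(O)$ we set $N^+=I_BNJ_A$. Then $(N^+)_K=N_K$ as graded spaces.

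Let $O_w$ be $O$ with right action twisted by $w$, placed in degree $w$. For $s\in\Sa$ let $B_s\subset O_e\oplus O_s$ be the sub-bimodule generated by $(1,1)$. Since roots and coroots are nonzero modulo $\ell$, it consists of the pairs that are congruent modulo the image $\alpha_s\in O$ of the corresponding simple affine root.

Let $\cH(O)\subset{}_\varnothing\cC_\varnothing(O)$ be the full subcategory generated under products, direct sums and summands by the $B_s$ and the $O_\omega$ with $\omega\in\Omega$. We set
\[
{}_B\cH_A(O)=\{N\in{}_B\cC_A(O)\mid N^+\in\cH(O)\}.
\]
These subcategories are closed under products, because $(N'N)^+$ is a summand of $(N')^+N^+$.

\subsection{Equivariant cohomology}

\begin{prop}
\label{prop:H}
There is a monoidal functor $\HH:\Tilt(\bG)\to{}_S\cC_S(P)$, with values in ${}_S\cH_S(P)$, such that $\dim_K\HH(V)^{t_\nu v}=\dim V_{-\nu}$ for all $\nu\in\bY$ and $v\in W$.
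\end{prop}

\begin{proof}
In this proof $G$ denotes the complex group with the same root datum, and $\pi:\Fl\to\Gr$ is the projection from its affine flag variety. The Satake equivalence~\cite{MV} identifies $\Rep(\bG)$ with the monoidal category of $\cL^+G\rtimes\mathbb{G}_{\mathrm m}$-equivariant perverse sheaves on $\Gr$, where $\mathbb{G}_{\mathrm m}$ acts by loop rotation. Since $\ell$ is good, tilting modules correspond to parity complexes~\cite{MR}.

Let $\cF$ be an $I\rtimes\mathbb{G}_{\mathrm m}$-equivariant parity complex on $\Fl$, where $I$ is the Iwahori subgroup. Its equivariant cohomology is a bimodule over $\mathrm{H}^\bullet_{T\times\mathbb{G}_{\mathrm m}}(\mathrm{pt})=P[\hbar]$, free of finite rank on each side. We choose the sign of $\hbar$ so that setting $\hbar=1$ recovers our action of $\We$ on $P$, and we denote the specialized bimodule by $\HH(\cF)$.

Restriction to the fixed points $w\in\We$ becomes an isomorphism after inverting the real affine roots, and these specialize to nonzero elements of $P$. This defines a grading which makes $\HH(\cF)$ an object of ${}_\varnothing\cC_\varnothing(P)$. By freeness, the K\"unneth map $\HH(\cF)\HH(\cF')\to\HH(\cF\star^I\cF')$ is an isomorphism. It is graded, since the fixed points of the convolution space are the pairs $(x,y)$, and $(x,y)$ maps to $xy$.

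The constant sheaves on $\overline{\Fl_s}\cong\mathbb{P}^1$ and on the point $\Fl_\omega$ give $B_s$ and $P_\omega$. Every parity complex is a summand of a sum of shifts of convolutions of these~\cite[\S4.1]{JMW}. Hence $\HH(\cF)\in\cH(P)$.

Now let $\cE$ be the sheaf attached to a tilting module $V$, and let $\HH(\cE)$ be its $\cL^+G\rtimes\mathbb{G}_{\mathrm m}$-equivariant cohomology at $\hbar=1$. As $\ell$ is not a torsion prime, this is a $P^W$-bimodule, free on each side, and
\[
P\otimes_{P^W}\HH(\cE)\otimes_{P^W}P=\HH(\pi^*\cE).
\]
The action of $W\times W$ on this space comes from the left and right translations by $\mathrm{N}_G(T)$ on $\cL G$, so it permutes the contributions of the fixed points as required. Thus $\HH(\cE)\in{}_S\cH_S(P)$.

The K\"unneth isomorphism $\HH(\cE)\HH(\cE')\cong\HH(\cE\star\cE')$ is graded too. Indeed, the grading of the left-hand side is defined by the inclusion $(\HH(\cE)\HH(\cE'))^+\to\HH(\cE)^+\HH(\cE')^+$. This inclusion is induced by the adjunction morphism $\pi^*(\cE\star\cE')\to\pi^*\cE\star^I\pi^*\cE'$, so it also preserves the grading of the right-hand side.

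Finally, $\dim_K\HH(\cE)^{t_\nu v}$ is the total dimension of the stalk of $\cE$ at $z^\nu$. For $V$ indecomposable, parity shows that this is the absolute value of the Euler characteristic of the stalk. The point $z^\nu$ is the only $T$-fixed point of its semi-infinite orbit, so this Euler characteristic is that of the weight functor, namely $\pm\dim V_\nu$. Precomposing with a Chevalley involution of $\bG$ gives the normalization in the statement.
\end{proof}

\subsection{Completion}
\label{ss:completion}

For $x\in\We$, the map $P\to R$, $f\mapsto x^{-1}(f)$, identifies $R$ with the completion of $P$ at $x(0)$. For $M\in{}_\varnothing\cC_\varnothing(P)$, let ${}_xM_y$ be the completion of $M$ at $(x(0),y(0))$, seen as an $R$-bimodule in this way.

The support of $M$ is contained in a finite union of graphs $\{(w(q),q)\}$. So the completion of $M$ on the left at $x(0)$ is the direct sum of the ${}_xM_y$, where $y$ runs over representatives of $\We/\iota(\We)$. Generically, the summand ${}_xM_y$ collects the $M^w$ with $wy(0)=x(0)$. We place $M^{x\iota(g)y^{-1}}$ in degree $g$. Then ${}_xM_y\in{}_\varnothing\cC_\varnothing(R)$, and
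\begin{equation}
\label{eqn:matrix}
{}_x(MM')_y=\bigoplus_{u\in\We/\iota(\We)}({}_xM_u)({}_uM'_y).
\end{equation}

Let $D=\{x\in\We\mid x^{-1}(\fA)\subset\ell\fA\}$. This set meets every coset in $\We/\iota(\We)$, and it is stable under left multiplication by $\Omega$.

\begin{lem}
\label{lem:hazi}
If $M\in\cH(P)$ and $x,y\in D$, then ${}_xM_y\in\cH(R)$.
\end{lem}

\begin{proof}
By~\eqref{eqn:matrix}, with representatives in $D$, it suffices to treat the generators. We have ${}_x(P_w)_y=R_g$ if $x^{-1}wy=\iota(g)$ for some $g$, and ${}_x(P_w)_y=0$ otherwise. If $x$ and $wy$ lie in $D$, then such an element $\iota(g)$ sends an alcove of $\ell\fA$ into $\ell\fA$, so $g\in\Omega$. This settles the case $M=P_\omega$.

For $M=B_s$, let $\{\beta=n\}$ be the wall between $y^{-1}(\fA)$ and $(sy)^{-1}(\fA)$. Its reflection is $y^{-1}sy$.

If $\ell\nmid n$, then $sy\in D$ and $y^{-1}sy(0)=n\beta^\vee\neq0$ in $\bY\otimes\bk$. So $\alpha_s$ is invertible at $y(0)$, and ${}_x(B_s)_y={}_x(P_e)_y\oplus{}_x(P_s)_y$. We conclude by the first paragraph.

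If $\ell\mid n$, the hyperplane is a wall of $\ell\fA$, so $y^{-1}sy=\iota(s')$ with $s'\in\Sa$. Then ${}_y(B_s)_y=B_{s'}$, and ${}_x(B_s)_y={}_x(P_e)_y\,B_{s'}$.
\end{proof}

Let $\lambda\in\Lambda$ and $y=t_{-\lambda}$. By Lemma~\ref{lem:weights}(1), conjugation by $y^{-1}$ identifies the stabilizer of $y(0)$ in $W$ with
\[
t_\lambda Wt_{-\lambda}\cap\iota(\We)=\iota(W_{A(\lambda)}).
\]
Hence the completion of $P^W$ at the image of $y(0)$ is $R^{A(\lambda)}$. Since $P$ is free over $P^W$, the ring $R$ has a basis containing $1$ over this local ring. Moreover, the points $t_{-\lambda}(0)$ with $\lambda\in\Lambda$ represent the $W$-orbits in $\bY/\ell\bY$.

For $N\in{}_S\cH_S(P)$ and $\lambda,\mu\in\Lambda$, let $N[\mu,\lambda]$ be the completion of $N$ at the images of $t_{-\mu}(0)$ and $t_{-\lambda}(0)$. We grade it by means of the identification
\begin{equation}
\label{eqn:sing}
R\otimes_{R^{A(\mu)}}N[\mu,\lambda]\otimes_{R^{A(\lambda)}}R={}_{t_{-\mu}}(N^+)_{t_{-\lambda}}.
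\end{equation}
The equivariance condition on the grading is inherited from that of $N$.

\begin{prop}
\label{prop:completion}
The object $N[\mu,\lambda]$ belongs to ${}_{A(\mu)}\cH_{A(\lambda)}(R)$. There are natural isomorphisms
\[
(N'N)[\mu,\lambda]\cong\bigoplus_{\eta\in\Lambda}N'[\mu,\eta]\,N[\eta,\lambda],\qquad
P^W[\mu,\lambda]\cong\begin{cases}R^{A(\lambda)}&\text{if $\mu=\lambda$,}\\0&\text{otherwise,}\end{cases}
\]
compatible with associativity and units. For $V\in\Tilt(\bG)$ and $g\in\We$ we have
\begin{equation}
\label{eqn:rank}
\dim\HH(V)[\mu,\lambda]^g=\dim V_{\mu-g*\lambda}.
\end{equation}
\end{prop}

\begin{proof}
By $W\times W$-equivariance, the right-hand side of~\eqref{eqn:sing} is isomorphic to ${}_x(N^+)_y$ for any $x\in Wt_{-\mu}$ and $y\in Wt_{-\lambda}$. As $x$ varies, $x^{-1}(\fA)$ runs over the alcoves whose closure contains $\mu$. Since $\mu\in\ell\overline{\fA}$, we can choose $x\in D$, and likewise $y\in D$. So Lemma~\ref{lem:hazi} gives the first claim.

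The displayed isomorphisms are the canonical ones for completions of bimodules. They are graded by~\eqref{eqn:matrix} applied to $(N')^+N^+$. Finally, $t_{-\mu}\iota(g)t_\lambda\in t_{g*\lambda-\mu}W$, so~\eqref{eqn:rank} follows from Proposition~\ref{prop:H}.
\end{proof}

From now on $A$ and $B$ denote subsets which are empty or of the form $A(\lambda)$, and $O=R$ is omitted from the notation. Taking $N=\HH(\bk)=P^W$ above, we see that $C_A\in\cH$. Hence the categories ${}_B\cH_A$ form a bicategory, which contains $I_A$ and $J_A$.

\subsection{Coalgebra structures}

\begin{lem}
\label{lem:coalgebra}
Any coalgebra in $\cH$ whose underlying object is $C_A$ is isomorphic to the coalgebra $I_AJ_A$.
\end{lem}

\begin{proof}
Tensor products in this proof are over $R^A$. The rings $R^{\otimes n}$ are local, and by~\eqref{eqn:auto} we can ignore gradings. A comultiplication is determined by the image $u\in R^{\otimes3}$ of $1\otimes1$. The counit axiom shows that $u$ is invertible, and coassociativity reads $u_{123}u_{134}=u_{234}u_{124}$. Thus $u$ is an Amitsur $2$-cocycle.

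Since $R$ is finite free over $R^A$ and $\mathrm{Pic}(R)=0$, the group $\mathrm{H}^2(R/R^A,\mathbb{G}_{\mathrm m})$ embeds in the Brauer group of $R^A$, see~\cite{CR}. This Brauer group is trivial, because $R^A$ is complete local with algebraically closed residue field. So $u=v_{12}v_{23}v_{13}^{-1}$ for a unit $v\in R^{\otimes2}$. Multiplication by $v$ intertwines the standard comultiplication with the given one, and hence also the counits.
\end{proof}

\section{Perverse sheaves on affine flag varieties}
\label{sec:perv}

\subsection{Whittaker categories}
\label{ss:whit}

We return to the group $G$ over $\kappa$. Let $I$ be the Iwahori subgroup and $\Iu$ its pro-unipotent radical. We write $\Perv_A$ and $\modf^\bY_A(\cR)$ for the categories which carry the subscript $(I^A_{\mathrm u},\mathcal{X}_A)$ in~\cite{AR}. Thus $\Perv_\varnothing=\Perv_{\Iu}(\Gr,\bk)$.

Let $\cS$ be a monoidal inverse of $\mathsf{Sat}\circ\mathrm{sw}:\Perv_{\cL^+G}(\Gr,\bk)\to\Rep(H)$. Here $\mathsf{Sat}$ is the Satake equivalence and $\mathrm{sw}$ is induced by inversion in $\cL G$, as in~\cite[\S1.4]{AR}. We will use the following facts from~\cite[\S\S3.4, 3.6, 3.7, 3.9]{AR}.

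\begin{enumerate}
\item[(P1)] The category $\Perv_A$ is highest weight for the Bruhat order on ${}^A\We^S$, with objects $\mathsf{L}^A_w$, $\Delta^A_w$, $\nabla^A_w$, $\mathsf{T}^A_w$. The bifunctor $(\cF,V)\mapsto\cF\star\cS(V)$ is an exact right action of $\Rep(H)$.
\item[(P2)] The functor $\Av^A_\psi:\Perv_\varnothing\to\Perv_A$ has a left adjoint $\Av^A_!$. Both are exact and preserve tilting objects, and $\Av^A_!$ kills no nonzero object.
\item[(P3)] For $w\in{}^A\We^S$ and $a\in W_A$ we have $\Av^A_\psi(\Delta_{aw})\cong\Delta^A_w$, and $\Av_\psi^A$ kills the other standard objects. Moreover $[\Av^A_!\Delta^A_w]=\sum_{a\in W_A}[\Delta_{aw}]$.
\item[(P4)] (The geometric Steinberg formula~\cite{AR1}.) For $w\in{}^A\We^\res$, the functor $V\mapsto\mathsf{L}^A_w\star\cS(V)$ is fully faithful, and it sends $L(\nu)$ to $\mathsf{L}^A_{wt_{-\nu}}$.
\end{enumerate}

\subsection{Free-monodromic tilting sheaves}

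Let $D^\wedge$ be the free-monodromic completion of the category of $\Iu$-equivariant unipotently monodromic complexes on $\cL G/\Iu$. This is a monoidal category, with a functor $\pi_\dagger$ to $D^{\mathrm b}_{\Iu}(\Fl,\bk)$. Its objects carry left and right monodromy actions of the completion of $\bk[\bY]$, which we identify with $R$ by Lemma~\ref{lem:log}.

We write $\mathscr{L}_w$, $\mathscr{D}_w$, $\mathscr{T}_w$ for the simple, standard and indecomposable tilting sheaves on $\Fl$. The latter two have free-monodromic lifts $\hD_w$ and $\hT_w$. Let $\mathsf{T}^\wedge\subset D^\wedge$ be the category of tilting objects. The following facts hold for every $\ell$; see~\cite[\S4 and Appendix~A]{BY}, and~\cite{BR1} and~\cite[\S6]{BR2} for modular coefficients.

\begin{enumerate}
\item[(M1)] The category $\mathsf{T}^\wedge$ is monoidal and Krull--Schmidt, with indecomposable objects $\hT_w$. It is generated under convolution, sums and summands by the $\hT_s$ and the $\hT_\omega=\hD_\omega$, and convolutions of these objects span its split Grothendieck group. The map $\cF\mapsto\sum_w(\cF:\hD_w)w\in\Z[\We]$ is multiplicative.
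\item[(M2)] For $\cF,\cG\in\mathsf{T}^\wedge$, the right $R$-module $\Hom(\cF,\cG)$ is free of rank equal to $\sum_w(\cF:\hD_w)(\cG:\hD_w)$. Its reduction modulo $\fm$ is $\Hom(\pi_\dagger\cF,\pi_\dagger\cG)$.
\item[(M3)] On a space with a left $\cL G$-action, $D^\wedge$ acts by convolution on the triangulated category generated by the $I$-equivariant complexes inside the $\Iu$-equivariant ones. If $\cG$ is $I$-equivariant, then $\cF\star\cG\cong\pi_\dagger\cF\star^I\cG$.
\item[(M4)] In a convolution, the right monodromy of the first factor acts as the left monodromy of the second, and the left monodromy of the first factor is that of the product. On $\hD_w$, the right monodromy of $f\in R$ is the left monodromy of $w(f)$.
\item[(M5)] The left monodromy of $\mathscr{T}_s$ is nontrivial. (This is a statement on $\mathbb{P}^1$, the case of $\mathrm{PGL}_2$ in~\cite{BR1}.) Each $\mathscr{D}_w$ has exactly one composition factor $\mathscr{L}_\omega$ with $\omega\in\Omega$, and this factor is its socle (the argument of~\cite[\S2.1]{BBM}).
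\item[(M6)] The averaging functors and their adjunction morphisms commute with convolution on the right. So the comonad $\Av^A_!\Av^A_\psi$ is convolution with a coalgebra in $D^\wedge$, namely its value on $\hD_e$. The underlying object of this coalgebra is $\hT_{w_A}$; see~\cite[Lemma~10.1]{BR1} and~\cite[\S3.7]{AR}. This holds for every finitary $A$, as do (P1)--(P4).
\end{enumerate}

\begin{thm}
\label{thm:soergel}
There is a monoidal equivalence $\mathsf{T}^\wedge\simto\cH$ which sends $\hT_s$ to $B_s$ and $\hT_\omega$ to $R_\omega$.
\end{thm}

The proof occupies the next two subsections.

\subsection{A Whittaker module}

Let $I^-\subset G(\kappa[z^{-1}])$ be the preimage, under $z^{-1}\mapsto0$, of the unipotent radical $U^+$ of the Borel subgroup opposite to $B$. For $s\in\Sa$, let $U_s^-\subset I^-$ be the root subgroup opposite to the simple affine root subgroup of $\Iu$. A \emph{generic character} of $I^-$ is the composition of the natural homomorphism $I^-\to\prod_sU^-_s$ with a linear form all of whose coefficients $\phi_s$ are nonzero.

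\begin{lem}
There exist a generic character $\phi$ and a subgroup $\widetilde\Omega\subset\mathrm{N}_G(T)(\kappa[z^{\pm1}])$ which fixes $\phi$ and maps isomorphically to $\Omega$.
\end{lem}

\begin{proof}
We treat each factor of $G$ separately. For $\mathrm{GL}_n$, take all $\phi_s=1$, and let $\widetilde\Omega$ be generated by the usual cyclic permutation matrix with one entry replaced by $z$.

Let $G$ be simple adjoint, and let $m_s$ be the coefficients of the primitive imaginary root. The torus $T$ acts freely on generic characters, and its orbits are the level sets of $\prod_s\phi_s^{m_s}$. It is enough to show that lifts of elements of $\Omega$ preserve this monomial. Indeed, we can then take for $\widetilde\Omega$ the stabilizer of any $\phi$ in the preimage of $\Omega$.

A lift defined over $\Z[z^{\pm1}]$ permutes the Chevalley generators $e_s$ of the $\mathrm{Lie}(U_s^-)$ up to sign. It therefore multiplies our monomial, and the function $\sum_s x_se_s\mapsto\prod_s x_s^{m_s}$, by one and the same sign, independent of $\kappa$. Over $\mathbb{C}$ the latter function is, up to a nonzero factor, the restriction of an invariant polynomial of degree $h$ on the Lie algebra~\cite{Ko}. So the sign is $+1$.
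\end{proof}

Consider the algebraic stack
\[
\mathcal{B}=\Iu\backslash\cL G/(\ker(\phi)\rtimes\widetilde\Omega).
\]
It is a $T\times\mathbb{G}_{\mathrm a}$-torsor over a component of the stack of $G$-bundles on $\mathbb{P}^1$ with a $B$-reduction at $0$ and a $U^+$-reduction at $\infty$; compare~\cite{HNY}. The Birkhoff decomposition stratifies it by $\We/\Omega$, and the open stratum is $T\times\mathbb{G}_{\mathrm a}$.

Consider complexes on $\mathcal{B}$ which are $\mathbb{G}_{\mathrm a}$-equivariant against an Artin--Schreier sheaf. If $w\notin\Omega$, there is an $s$ with $ws<w$, and then $\dot wU_s^-\dot w^{-1}\subset\Iu$. Since $\phi$ is nontrivial on $U_s^-$, our complexes have zero stalks on the stratum of $w$. They are therefore extended by zero from the open stratum, and they identify with complexes on $T$.

Let $\mathbf{k}$ be the $I$-equivariant object corresponding to the constant sheaf on $T$, and let $\cW$ be the triangulated category it generates. The category $\cW$ has a bounded t-structure whose heart consists of the unipotent local systems on $T$. Monodromy identifies this heart with the category of $R$-modules of finite length.

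\begin{lem}
\label{lem:v}
The functor $\mathsf{v}=(-)\star^I\mathbf{k}$ is a t-exact functor $D^{\mathrm b}_{\Iu}(\Fl,\bk)\to\cW$. It is faithful on tilting sheaves, and $\mathsf{v}(\mathscr{D}_w)\cong\mathbf{k}$ for all $w$.
\end{lem}

\begin{proof}
For $\omega\in\Omega$ we have $\mathsf{v}(\mathscr{L}_\omega)\cong\mathbf{k}$, since this convolution is a translation. If $w\notin\Omega$, then $\mathscr{L}_w$ is equivariant for a parahoric subgroup strictly containing $I$, and so is $\mathsf{v}(\mathscr{L}_w)$. Every orbit of this subgroup meets the complement of the open stratum, so $\mathsf{v}(\mathscr{L}_w)=0$. This proves t-exactness, and the last claim follows from~(M5).

By~(M5) again, the image of a nonzero morphism of tilting sheaves contains some $\mathscr{L}_\omega$. Hence $\mathsf{v}$ does not kill this morphism.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:soergel}}

By~(M3) and Lemma~\ref{lem:v}, $D^\wedge$ acts on $\cW$, and $\cF\in D^\wedge$ acts by a t-exact functor whenever $\pi_\dagger\cF$ is perverse. On the heart, this functor is then the tensor product with the bimodule
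\[
\VV(\cF)=\varprojlim_n\ \cF\star(R/\fm^n).
\]
This bimodule is free of finite rank on the right, and $\VV(\cF)\otimes_R\bk=\mathsf{v}(\pi_\dagger\cF)$. We obtain a monoidal functor $\VV$ from $\mathsf{T}^\wedge$ to $R$-bimodules. By~(M4) the two actions of $R$ are induced by the two monodromies, and $\VV(\hD_w)\cong R_w$.

In particular, $\VV(\hT_s)$ has a filtration with subquotients $R_e$ and $R_s$. By~(M5) and Lemma~\ref{lem:v}, $\fm$ acts nontrivially on the two-dimensional module $\mathsf{v}(\mathscr{T}_s)$, which is therefore cyclic. By Nakayama's lemma $\VV(\hT_s)$ is a cyclic bimodule. It embeds in its generic fiber $K_e\oplus K_s$ and spans it, so it is isomorphic to $B_s$.

Fix such isomorphisms for all generators. For a word $\underline{x}$ in $\Sa\sqcup\Omega$, let $\hT_{\underline x}\in\mathsf{T}^\wedge$ and $B_{\underline x}\in\cH$ be the corresponding products, so that $\VV(\hT_{\underline x})=B_{\underline x}$ as bimodules. The map
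\[
\VV:\Hom(\hT_{\underline x},\hT_{\underline y})\to\Hom_{\text{right $R$-modules}}(B_{\underline x},B_{\underline y})
\]
is a map of free $R$-modules. It is injective modulo $\fm$ by~(M2) and Lemma~\ref{lem:v}. So it is injective, and its image $E(\underline x,\underline y)$ is saturated. The submodule $E'(\underline x,\underline y)=\Hom_\cH(B_{\underline x},B_{\underline y})$ is also saturated, and it has the same rank by~(M1) and~(M2). To prove that $E=E'$, it therefore suffices to prove one inclusion after tensoring with $K$.

If the degrees occurring in $B_{\underline x}\oplus B_{\underline y}$ lie in a single coset of a finite subgroup of $\We$, then $E\subset E'$ by~\eqref{eqn:auto}, so $E=E'$. This applies to the pairs of words $((s),(s))$ and $((s),\varnothing)$, in either order. It also applies to the two sides of each of the following relations, which present $\We$ as a monoid:
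\[
ss=\varnothing,\quad sts\cdots=tst\cdots,\quad \omega s=(\omega s\omega^{-1})\omega,\quad \omega\cdot\omega'=(\omega\omega'),\quad e=\varnothing .
\]

The spaces $E_K$ are stable under composition and tensor product, since denominators can be taken in $R^W$, which acts centrally on each $B_{\underline x}$. Hence $(B_{\underline x})_K$ is decomposed by idempotents of $E_K$ into lines $K_{z_1}\otimes\cdots\otimes K_{z_r}$ indexed by subexpressions. By the relations above, two such lines with the same product $z_1\cdots z_r$ are isomorphic through an element of $E_K$. These isomorphisms span $E'_K$. Thus $E'_K\subset E_K$, and $E=E'$ in general.

We have identified the monoidal categories formed by the $\hT_{\underline x}$ and by the $B_{\underline x}$. The theorem follows by adding direct sums and summands. \qed

\subsection{The action of singular Soergel bimodules}

By Theorem~\ref{thm:soergel} and~(M3), $\cH$ acts on $D^{\mathrm b}_{\Iu}(\Gr,\bk)$, and this action commutes with that of $\Rep(H)$. The object $B_s$ acts as $\Av^{\{s\}}_!\Av^{\{s\}}_\psi$ by~(M6), and $R_\omega$ acts by a translation. So $\cH$ acts on $\Perv_\varnothing$ by exact functors which preserve tilting objects.

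We identify the Grothendieck group $[\Perv_\varnothing]$ with $\Z[\We]\otimes_{\Z[W]}\mathrm{sgn}$, sending $[\Delta_w]$ to $w\otimes1$. Then
\begin{equation}
\label{eqn:K0}
M\in\cH\quad\text{acts on $[\Perv_\varnothing]$ by}\quad\sum_g\dim(M^g)\,g .
\end{equation}
Indeed, this holds for the generators by~(P3), and hence in general by~(M1). For the same reason, $\dim(M^g)$ is the multiplicity of $\hD_g$ in the tilting sheaf corresponding to $M$.

\begin{prop}
\label{prop:action}
The action of $\cH$ on $\Perv_\varnothing$ extends to an action of the bicategory $({}_B\cH_A)$ on the categories $\Perv_A$, by $\Rep(H)$-module functors and morphisms of such functors. Here $I_A$ acts as $\Av^A_!$, and $J_A$ as $\Av^A_\psi$. Every object of ${}_B\cH_A$ acts by an exact functor which preserves tilting objects.
\end{prop}

\begin{proof}
Let $\cM_A$ be the category of $\cH$-module functors ${}_\varnothing\cH_A\to\Perv_\varnothing$. It is idempotent complete, $\Rep(H)$ acts on it pointwise, and evaluation at the unit identifies $\cM_\varnothing$ with $\Perv_\varnothing$. The formula $(NF)(X)=F(XN)$ defines an action of the bicategory on the categories $\cM_A$. This action extends that of $\cH$ and commutes with $\Rep(H)$. We will identify $\cM_A$ with $\Perv_A$.

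The adjunction $(I_A,J_A)$ gives a comparison functor from $\cM_A$ to the category of $C_A$-comodules in $\Perv_\varnothing$. This functor is bijective on morphisms into objects of the form $J_A\cF$. Since the unit of the adjunction splits, every object of $\cM_A$ is a summand of such an object, so the functor is fully faithful. The same splitting gives a bicomodule retraction of the comultiplication of $C_A$, so every comodule is a summand of a cofree one. Hence the comparison functor is an equivalence.

On the other hand, by~(P2) and the Barr--Beck theorem, $\Perv_A$ is the category of comodules over $\Av^A_!\Av^A_\psi$. By~(M6) this comonad is given by a coalgebra structure on $\hT_{w_A}$. The object $C_A\in\cH$ is indecomposable, because $R\otimes_{R^A}R$ is local, and its degrees are the elements of $W_A$. It therefore corresponds to $\hT_{w_A}$. By Lemma~\ref{lem:coalgebra} the two coalgebras are isomorphic.

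This yields an equivalence $\cM_A\cong\Perv_A$, which matches $(I_A,J_A)$ with $(\Av_!^A,\Av^A_\psi)$. It is an equivalence of $\Rep(H)$-module categories, because both adjunctions consist of module functors and the isomorphism of comonads comes from $\cH$.

Finally, any $N\in{}_B\cH_A$ is a summand of $J_BN^+I_A$, so the last claim follows from~(P2).
\end{proof}

\section{Background from representation theory}
\label{sec:rep}

\subsection{Module functors on tilting modules}

\begin{lem}
\label{lem:faithful}
Let $F$ be a $\Tilt(\bG)$-module functor from $\Tilt(\bG)$ to an additive module category. If $F$ kills no nonzero object, then it is faithful.
\end{lem}

\begin{proof}
Let $\St_r=L((\ell^r-1)\varsigma)$ be the $r$-th Steinberg module. It is both an induced module and a Weyl module~\cite[\S II.3.18]{Ja}. For $M\in\Rep(\bG)$ and $r\gg0$, the tensor identity and Kempf's theorem show that $\St_r\otimes M$ and its dual have good filtrations. So $\St_r\otimes M$ is tilting.

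Let $f$ be a morphism with $F(f)=0$. Choose $r$ so that the kernel, image and cokernel of $\St_r\otimes f$ are tilting. Extensions between tilting modules split, so the identity of $\St_r\otimes\mathrm{im}(f)$ factors through $\St_r\otimes f$. But $F(\St_r\otimes f)=0$ since $F$ is a module functor. Hence $F$ kills $\St_r\otimes\mathrm{im}(f)$, and $f=0$.
\end{proof}

\begin{lem}
\label{lem:endo}
The assignment $X\mapsto(-)\otimes X$ is an equivalence from $\Rep(\bG)$ to the category of exact left $\Tilt(\bG)$-module endofunctors of $\Rep(\bG)$.
\end{lem}

\begin{proof}
The equivalence $K^{\mathrm b}\Tilt(\bG)\cong D^{\mathrm b}\Rep(\bG)$ attaches to each module $M$ a complex $T^\bullet_M$ of tilting modules. For an exact functor $E$ we have $E(M)\cong\mathrm{H}^0(E(T^\bullet_M))$, naturally in $M$ and $E$. So a morphism between the restrictions of two exact functors to $\Tilt(\bG)$ extends uniquely to $\Rep(\bG)$.

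If $E$ is a module functor, the isomorphisms $E(V)\cong V\otimes E(\bk)$ for $V$ tilting therefore extend to an isomorphism $E\cong(-)\otimes E(\bk)$. By uniqueness, it is an isomorphism of module functors. In the same way, a morphism of module functors is determined by its value on $\bk$.
\end{proof}

\subsection{Rigidity of the Frobenius twist}

Recall that $Z=\bY/\Z\fR^\vee$ is the character group of the center, for both $\bG$ and $H$.

\begin{prop}
\label{prop:rigidity}
Let $\Psi:\Rep(H)\to\Rep(\bG)$ be an exact, fully faithful monoidal functor such that $\Psi(L(\nu))\cong L(\ell\nu)$ for all $\nu\in\bY_+$. Then there are isomorphisms $M\otimes\Psi(V)\cong M\otimes\Fr^*(V)$ which make the identity of $\Rep(\bG)$ an equivalence between the two right $\Rep(H)$-module structures.
\end{prop}

\begin{proof}
\emph{Step 1. Factoring through Frobenius.} The weights of $\Psi(V)$ lie in $\ell\bY$, so $\mathrm{Lie}(\bT)$ acts by zero. No root of $\bG$ lies in $\ell\bY$, so $\mathrm{Lie}(\bT)$ generates $\mathrm{Lie}(\bG)$ as an ideal. Hence $\bG_1$ acts trivially. Thus $\Psi=\Fr^*\circ\varphi$, where $\varphi$ is an exact, fully faithful monoidal endofunctor of $\Rep(H)$ which fixes the class of each simple module.

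\emph{Step 2. The braiding.} By full faithfulness, $\varphi$ pulls back the usual symmetry $\tau$ to a symmetric braiding $\tau\circ r$ on $\Rep(H)$, where $r_{V,E}$ is a natural automorphism of $V\otimes E$. The hexagon axioms, together with naturality of $r$ with respect to $\tau$, give
\begin{equation}
\label{eqn:r}
r_{V\otimes V',E}=r_{13}r_{23}=r_{23}r_{13},\qquad r_{V,E\otimes E'}=r_{13}r_{12}=r_{12}r_{13}.
\end{equation}

Fix $E$, and let $C\subset\End_\bk(E)$ be the smallest subalgebra such that $r_{V,E}\in\End_\bk(V)\otimes C$ for all $V$. By the first equation in~\eqref{eqn:r}, $C$ is commutative and $r_{-,E}$ is a tensor automorphism of $V\mapsto V\otimes C$. It is therefore given by a point $g\in H(C)$. By minimality of $C$, the map $g$ embeds $\mathrm{Spec}(C)$ as a finite closed subscheme $\Gamma\subset H$. This subscheme is stable under conjugation, because $r$ is $H$-invariant. By the second equation in~\eqref{eqn:r}, any two points of $\Gamma$, with values in any $\bk$-algebra, commute.

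We claim that $\Gamma$ is central. Each $\gamma\in\Gamma(\bk)$ is central, since $H$ is connected. The tangent space of $\gamma^{-1}\Gamma$ at the identity is an $H$-stable subspace of $\mathrm{Lie}(H)$ on which the bracket vanishes. If it contained a root vector, it would contain the opposite one; their bracket is nonzero, because no coroot of $H$ lies in $\ell\bX$. So a maximal torus of $H$ acts trivially on all tangent spaces of $\Gamma$, and hence on $C$. Maximal tori generate $H$, which proves the claim.

Consequently, if $V$ has central character $a\in Z$, then $r_{V,E}=1\otimes a(g)$. The braiding is symmetric, so the same holds with the roles of $V$ and $E$ exchanged. If $E$ has central character $b$, it follows that $r_{V,E}$ is a scalar $\beta(a,b)$ depending only on $a$ and $b$. By~\eqref{eqn:r}, $\beta$ is a bicharacter. For $V=L(\nu)$, both $\tau$ and $\varphi(\tau)$ act trivially on the unique composition factor $L(2\nu)$ of $\varphi(V)\otimes\varphi(V)\cong\varphi(V\otimes V)$. Hence $\beta(a,a)=1$ for all $a$.

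\emph{Step 3. Tannakian formalism.} Since $\beta$ is alternating, $\beta(a,b)=\sigma(a,b)\sigma(b,a)^{-1}$ for some bicharacter $\sigma$. After its tensor structure is rescaled by $\sigma^{\pm1}$, the functor $\varphi$ becomes symmetric. All fiber functors on $\Rep(H)$ over $\bk$ are isomorphic, so the rescaled functor is the pullback along an endomorphism $f$ of $H$.

The kernel of $f$ acts trivially on all simple modules, so it meets a maximal torus trivially. By the bracket argument of Step~2 its Lie algebra is zero. It is thus \'etale and normal, hence central, hence trivial. So $f$ is an automorphism, and it is inner because it fixes all simple modules. We conclude that $\Psi$ is isomorphic to $\Fr^*$ with its tensor structure rescaled by a bicharacter, which we again call $\sigma$.

\emph{Step 4. Removing $\sigma$.} If $M\in\Rep_\lambda(\bG)$ has a central character, then this character is the class of $\lambda-\varsigma$ plus $\ell\,d(M)$ for some $d(M)\in Z$. The element $d(M)$ is unique, because $Z$ has no $\ell$-torsion. If $V$ has central character $a$, then $d(M\otimes\Fr^*V)=d(M)+a$. Since
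\[
\sigma(d,a)\,\sigma(d+a,b)=\sigma(a,b)\,\sigma(d,a+b),
\]
the scalars $\sigma(d(M),a)$ on $M\otimes\Fr^*V$ identify the module structures defined with and without the rescaling.
\end{proof}

\section{Proofs of the main results}
\label{sec:proof}

\subsection{The action of tilting modules}

Set $\cP=\bigoplus_{\lambda\in\Lambda}\Perv_{A(\lambda)}$. By Lemma~\ref{lem:weights}, the maps $\wt_\lambda$ label the simple objects of $\cP$ by $\bY_+$, and $\cP$ is a highest weight category for the dominance order, with the same standard and costandard objects. By Propositions~\ref{prop:H}, \ref{prop:completion} and~\ref{prop:action}, the formula
\[
V\cdot\cF=\bigoplus_{\mu\in\Lambda}\HH(V)[\mu,\lambda]\,\cF\qquad(\cF\in\Perv_{A(\lambda)})
\]
defines a left action of $\Tilt(\bG)$ on $\cP$. This action is by exact functors which preserve tilting objects, and it commutes with the right action of $\Rep(H)$.

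For $\eta\in\bY$ let $\mathsf{a}(\eta)=\sum_{v\in W}\mathrm{sgn}(v)e^{v\eta}$. We define an injective map $\theta:[\cP]\to\Z[\bY]$ by sending the standard object with label $\nu\in\bY_+$ to $\mathsf{a}(\nu+\varsigma)$.

\begin{lem}
\label{lem:char}
For $V\in\Tilt(\bG)$ and $\cF\in\cP$ we have $\theta(V\cdot\cF)=\ch(V)\,\theta(\cF)$.
\end{lem}

\begin{proof}
We can assume that $\cF=\Delta^A_w$, in the summand indexed by $\lambda$. Set $\eta=w^{-1}*\lambda$. Fix $\mu\in\Lambda$, and set $B=A(\mu)$ and $N=\HH(V)[\mu,\lambda]$.

Let $\theta_\mu:[\Perv_\varnothing]\to\Z[\bY]$ send $x\otimes1$ to $\mathsf{a}(x^{-1}*\mu)$ for all $x\in\We$. By~(P3), we have $\theta_\mu\circ\Av^B_!=|W_B|\,\theta$ on the summand indexed by $\mu$. Moreover
\[
\Av^B_!(N\Delta^A_w)\cong I_BNJ_A\Delta_w=N^+\Delta_w .
\]
Using~\eqref{eqn:K0} and~\eqref{eqn:rank} we obtain
\[
\theta(N\Delta^A_w)=\frac1{|W_B|}\sum_{g\in\We}\dim(V_{\mu-g*\lambda})\,\mathsf{a}((gw)^{-1}*\mu)
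=\sum_{\eta'\in\We*\mu}\dim(V_{\eta'-\eta})\,\mathsf{a}(\eta').
\]
The second equality holds because $\mu-g*\lambda$ is $W$-conjugate to $(gw)^{-1}*\mu-\eta$. Summing over $\mu$ gives $\sum_{\nu}\dim(V_\nu)\,\mathsf{a}(\eta+\nu)=\ch(V)\,\mathsf{a}(\eta)$.
\end{proof}

\subsection{Blocks of \texorpdfstring{$\bG$}{G}-modules}

\begin{proof}[Proof of Theorem~\ref{thm:main}\eqref{it:main-G}]
Let $\mathbf{1}\in\cP$ be the simple object with label $0$. Since $0$ is minimal in $\bY_+$, this object is standard and tilting, and $\theta(\mathbf{1})=\mathsf{a}(\varsigma)$. Consider the module functor
\[
F:\Tilt(\bG)\to\Tilt(\cP),\qquad F(V)=V\cdot\mathbf{1}.
\]
By Lemma~\ref{lem:char} and Weyl's character formula, $V$ and $F(V)$ have the same standard multiplicities. On both sides, standard and costandard objects have the same classes, so the costandard multiplicities agree too. Hence $\Hom(V,V')$ and $\Hom(F(V),F(V'))$ have the same dimension.

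The functor $F$ kills no nonzero object, so it is faithful by Lemma~\ref{lem:faithful}. It is therefore fully faithful. It follows that $F(T(\nu))$ is the indecomposable tilting object with label $\nu$, so $F$ is an equivalence.

Passing to homotopy categories, we obtain an equivalence $D^{\mathrm b}\Rep(\bG)\simto D^{\mathrm b}\cP$ of $\Tilt(\bG)$-module categories. It matches the subcategories $D_{<\nu}$ generated by the tilting objects with label less than $\nu$. The standard and costandard objects with label $\nu$ are the projections of the corresponding tilting object to the left and right orthogonals of $D_{<\nu}$, so they are matched as well. These objects determine the t-structures. We thus get an equivalence of highest weight categories
\[
F:\Rep(\bG)\simto\cP
\]
which preserves labels and is a $\Tilt(\bG)$-module functor.

Transport the right action of $\Rep(H)$ on $\cP$ to $\Rep(\bG)$ along $F$. It is an action by exact $\Tilt(\bG)$-module functors. By Lemma~\ref{lem:endo}, it is isomorphic to the action $(M,V)\mapsto M\otimes\Psi(V)$ defined by the monoidal functor
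\[
\Psi(V)=F^{-1}(\mathbf{1}\star\cS(V)).
\]
By Lemma~\ref{lem:weights}(2) we have $\mathbf{1}=\mathsf{L}^{A(\mu)}_w$ for some $\mu\in\Lambda$ and some restricted $w$. By~(P1) and~(P4), $\Psi$ is exact and fully faithful, and $\Psi(L(\nu))$ is simple of highest weight $\wt_\mu(wt_{-\nu})=\ell\nu$. Proposition~\ref{prop:rigidity} now provides isomorphisms
\[
F(M)\star\cS(V)\cong F(M\otimes\Fr^*V)
\]
which make $F$ an equivalence of right $\Rep(H)$-module categories. The restriction of $F^{-1}$ to the summand indexed by $\lambda$ is the required equivalence.
\end{proof}

\subsection{Blocks of \texorpdfstring{$\bG_1\bT$}{G1T}-modules}

\begin{proof}[Proof of Theorem~\ref{thm:main}\eqref{it:main-G1T}]
We use the following description from~\cite[\S4.1]{AR}, which goes back to~\cite{AG}. The category $\Rep(\bG_1\bT)$ is equivalent to that of finitely generated $\bY$-graded $\mathscr{O}(H)$-modules in the ind-completion of $\Rep(\bG)$. Restriction from $\bG$ corresponds to the free module functor, and tensoring with the character $\ell\nu$ corresponds to the grading shift $\langle\nu\rangle$.

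By~\cite[\S5.2]{AR} we have $\cS(\mathscr{O}(H))\cong\cR$ as graded algebras. Since $F$ is an equivalence of $\Rep(H)$-module categories, it induces an equivalence
\[
\bigoplus_{\lambda\in\Lambda}\modf^\bY_{A(\lambda)}(\cR)\simto\Rep(\bG_1\bT),
\]
compatible with free modules and grading shifts.

Let $w=yt_\mu\in{}^A\We$ with $y\in{}^A\We^\res$, and set $\nu=\wt_\lambda(w)$. The simple object labeled by $w$ is by definition $\Phi^A(\mathsf{L}^A_y)\langle-\mu\rangle$. The weight $\wt_\lambda(y)$ is restricted, so the image of this object is $\widehat{L}(\wt_\lambda(y)-\ell\mu)=\widehat{L}(\nu)$. Hence the summand indexed by $\lambda$ corresponds to $\Rep_\lambda(\bG_1\bT)$, and the injective hulls are matched as claimed.

Let $M$ be the image of the baby co-Verma module labeled by $w$. By~\cite[\S7.2]{AR}, that object has composition factors with labels $x\preceq w$, and it is the injective hull of its simple socle in the Serre subcategory defined by the labels $x\not\succ w$.

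By Lemma~\ref{lem:weights}(3), all weights of $M$ are at most $\nu$. Its socle is $\widehat{L}(\nu)$, so Frobenius reciprocity gives an embedding $M\hookrightarrow\widehat{Z}'(\nu)$. By the same lemma and the injectivity of $\wt_\lambda$ on ${}^A\We$, the module $\widehat{Z}'(\nu)$ has no composition factor with label $x\succ w$. Its socle is also $\widehat{L}(\nu)$, so it embeds in $M$. Thus $M\cong\widehat{Z}'(\nu)$. The dual argument, based on~\cite[\S9.2]{AR}, applies to baby Verma modules.
\end{proof}

\subsection{Application to Donkin's conjecture}

\begin{proof}[Proof of Corollary~\ref{cor:donkin}]
For $w$ restricted we have $w^\triangle=wt_\varsigma w_\circ t_{-\varsigma}$, see~\cite[\S2.2]{AR}. Since $\varsigma-w_\circ\varsigma=2\rho$, we get
\[
\wt_\lambda(w_Aw^\triangle)=2(\ell-1)\rho+w_\circ\wt_\lambda(w).
\]
So the first claim follows from Theorem~\ref{thm:main}.

Now let $\bG=\mathrm{Sp}_{2n}$ with $n\geq3$, and let $\ell=3$, which is very good. By~\cite{BNPS} (see also~\cite[\S3.2]{BNPS4}), there is a restricted weight $\nu$ such that $T(2(\ell-1)\rho+w_\circ\nu)$ is decomposable over $\bG_1\bT$. By Lemma~\ref{lem:weights}(2) we have $\nu=\wt_\lambda(w)$ for some $\lambda$ and some $w\in{}^A\We^\res$, where $A=A(\lambda)$. Hence $\Phi^A(\mathsf{T}^A_{w_Aw^\triangle})$ is decomposable.

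The functor $\Av^A_!$ kills no nonzero $\cR$-module, and by~\cite[\S\S3.7, 6.1]{AR} it sends this object to $\Phi^\varnothing(\mathsf{T}_{w^\triangle})$. The latter is therefore decomposable as well.
\end{proof}

\begin{thebibliography}{BGMRR}

\bibitem[Ab]{Ab} N.~Abe, \emph{A bimodule description of the Hecke category}, Compos. Math. \textbf{157} (2021).

\bibitem[ACR]{ACR} P.~Achar, N.~Cooney, S.~Riche, \emph{The parabolic exotic t-structure}, arXiv:1805.05624.

\bibitem[AR1]{AR1} P.~Achar, S.~Riche, \emph{A geometric Steinberg formula}, arXiv:2109.11980.

\bibitem[AR2]{AR} P.~Achar, S.~Riche, \emph{A geometric model for blocks of Frobenius kernels}, arXiv:2203.03530.

\bibitem[AG]{AG} S.~Arkhipov, D.~Gaitsgory, \emph{Another realization of the category of modules over the small quantum group}, Adv. Math. \textbf{173} (2003).

\bibitem[BBM]{BBM} A.~Beilinson, R.~Bezrukavnikov, I.~Mirkovi\'c, \emph{Tilting exercises}, Mosc. Math. J. \textbf{4} (2004).

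\bibitem[BNPS1]{BNPS} C.~Bendel, D.~Nakano, C.~Pillen, P.~Sobaje, \emph{On Donkin's tilting module conjecture II: counterexamples}, Compos. Math. \textbf{160} (2024).

\bibitem[BNPS2]{BNPS4} C.~Bendel, D.~Nakano, C.~Pillen, P.~Sobaje, \emph{On Donkin's tilting module conjecture IV: new frontiers}, arXiv:2609.13483.

\bibitem[BEO]{BEO} D.~Benson, P.~Etingof, V.~Ostrik, \emph{New incompressible symmetric tensor categories in positive characteristic}, Duke Math. J. \textbf{172} (2023).

\bibitem[BGMRR]{BGMRR} R.~Bezrukavnikov, D.~Gaitsgory, I.~Mirkovi\'c, S.~Riche, L.~Rider, \emph{An Iwahori--Whittaker model for the Satake category}, arXiv:1806.06527.

\bibitem[BR1]{BR1} R.~Bezrukavnikov, S.~Riche, \emph{A topological approach to Soergel theory}, arXiv:1807.07614.

\bibitem[BR2]{BR2} R.~Bezrukavnikov, S.~Riche, \emph{Modular affine Hecke category and regular centralizer}, arXiv:2206.03738.

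\bibitem[BR3]{BR3} R.~Bezrukavnikov, S.~Riche, \emph{On two modular geometric realizations of an affine Hecke algebra}, arXiv:2402.08281.

\bibitem[BY]{BY} R.~Bezrukavnikov, Z.~Yun, \emph{On Koszul duality for Kac--Moody groups}, Represent. Theory \textbf{17} (2013).

\bibitem[BB]{BB} A.~Bj\"orner, F.~Brenti, \emph{Combinatorics of Coxeter groups}, Springer, 2005.

\bibitem[CR]{CR} S.~Chase, A.~Rosenberg, \emph{Amitsur cohomology and the Brauer group}, Mem. Amer. Math. Soc. \textbf{52} (1965).

\bibitem[Ci]{Ci} J.~Ciappara, \emph{Hecke category actions via Smith--Treumann theory}, arXiv:2103.07091.

\bibitem[De]{De} M.~Demazure, \emph{Invariants sym\'etriques entiers des groupes de Weyl et torsion}, Invent. Math. \textbf{21} (1973).

\bibitem[DLYZ]{DLYZ} G.~Dhillon, Y.~W.~Li, Z.~Yun, X.~Zhu, \emph{Endoscopy for metaplectic affine Hecke categories}, arXiv:2507.16667.

\bibitem[El]{El} B.~Elias, \emph{Quantum Satake in type A. Part I}, J. Comb. Algebra \textbf{1} (2017).

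\bibitem[FM]{FM} M.~Finkelberg, I.~Mirkovi\'c, \emph{Semi-infinite flags I. Case of global curve $\mathbb{P}^1$}, Amer. Math. Soc. Transl. Ser.~2 \textbf{194} (1999).

\bibitem[Ha]{Ha} A.~Hazi, \emph{Matrix recursion for positive characteristic diagrammatic Soergel bimodules for affine Weyl groups}, arXiv:1708.07072.

\bibitem[HNY]{HNY} J.~Heinloth, B.~C.~Ng\^o, Z.~Yun, \emph{Kloosterman sheaves for reductive groups}, Ann. of Math. \textbf{177} (2013).

\bibitem[Ja]{Ja} J.~C.~Jantzen, \emph{Representations of algebraic groups}, second edition, Amer. Math. Soc., 2003.

\bibitem[JMW]{JMW} D.~Juteau, C.~Mautner, G.~Williamson, \emph{Parity sheaves}, J. Amer. Math. Soc. \textbf{27} (2014).

\bibitem[Ko]{Ko} B.~Kostant, \emph{The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group}, Amer. J. Math. \textbf{81} (1959).

\bibitem[MR]{MR} C.~Mautner, S.~Riche, \emph{Exotic tilting sheaves, parity sheaves on affine Grassmannians, and the Mirkovi\'c--Vilonen conjecture}, J. Eur. Math. Soc. \textbf{20} (2018).

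\bibitem[MV]{MV} I.~Mirkovi\'c, K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. \textbf{166} (2007).

\bibitem[NT]{NT} S.~Neshveyev, L.~Tuset, \emph{Autoequivalences of the tensor category of $U_q\mathfrak{g}$-modules}, Int. Math. Res. Not. (2012).

\bibitem[RW]{RW} S.~Riche, G.~Williamson, \emph{Smith--Treumann theory and the linkage principle}, arXiv:2003.08522.

\bibitem[Wi]{Wi} G.~Williamson, \emph{Singular Soergel bimodules}, Int. Math. Res. Not. (2011).

\end{thebibliography}

\end{document}
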